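\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theo]{Example}
\newtheorem{definition}[theo]{Definition}
\newenvironment{remark}{\vskip6pt\noindent{\it Remark:}}{\vskip6pt}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbb V}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\fr}{\mathfrak}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\delbar}{\overline\partial}
\newcommand{\IP}[1]{\langle #1\rangle}
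\newcommand{\Cour}[1]{[\![#1]\!]}

\begin{document}

\title{Reduction of metric structures and\\ compact strong HKT manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We strengthen Cavalcanti's results on the reduction of strong KT and hyper KT structures, and obtain compact strong HKT manifolds which are not built from hyper-K\"ahler manifolds and Lie groups. We prove that the Hilbert scheme of $j$ points on a Hopf surface $(\C^2\setminus 0)/\Gamma$, $\Gamma\subset\C^*$, is strong HKT. For $j\ge2$ its Bismut holonomy is $Sp(j-1)$, the largest that nonzero torsion allows, and its universal cover is the product of a line and an indecomposable compact manifold. This answers a question of Witten in every dimension $4j\geq 8$. We also remove the ambient complex structure from the reduction theorem. This yields simply connected examples, among them a generalized hyper-K\"ahler structure on $SU(3)$ which is not Bismut flat.
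\end{abstract}

\section*{Introduction}

A strong HKT manifold is a hyperhermitian manifold whose three complex structures are parallel for a metric connection with closed skew torsion, the Bismut connection. In \cite{Ca}, Cavalcanti used the reduction of Courant algebroids \cite{BCG} to determine when a strong KT or strong HKT structure descends to a quotient. He deduced that the smooth part of the moduli space of instantons over a strong KT, strong HKT or generalized K\"ahler 4-manifold inherits the structure of the 4-manifold. This unified theorems of L\"ubke and Teleman \cite{LT}, Moraru and Verbitsky \cite{MV} and Hitchin \cite{Hi}; see also \cite{BCG2}.

These moduli spaces are usually not compact, and compact strong HKT manifolds have proved hard to find. The known ones are locally products of a hyper-K\"ahler manifold and a Lie group, and whether there are others is asked in \cite{Wi,Pa}. Brienza, Fino, Grantcharov and Verbitsky \cite{BFGV} showed that there are no others with parallel torsion, and Bedulli and Marcocci \cite{BM} showed that invariant strong HKT metrics on Joyce's homogeneous spaces have parallel torsion. See \cite{BS} for a recent account. For the weaker Bismut--Hermitian--Einstein condition, new compact examples have been found in complex dimension three \cite{ALLR,PR}.

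The closest work to ours is Witten's \cite[Section 8]{Wi}. He observed that some moduli spaces of instantons on $S^3/\Z_n\times S^1$ are smooth and compact, and suggested that they might be new strong HKT manifolds. Their structure was left undetermined (cf.\ \cite[Section 3]{BFGV}).

Our main result identifies components of such moduli spaces and shows that they are indeed new. Let $S=(\C^2\setminus0)/\Gamma$, with $\Gamma\subset\C^*$ discrete and cocompact. We prove that \emph{for every $j\geq2$ the Hilbert scheme $S^{[j]}$ has a strong HKT structure with Bismut holonomy exactly $Sp(j-1)$, and its universal cover is $\R\times N$ with $N$ compact and indecomposable} (Theorems \ref{thm:hilb} and \ref{thm:hol}). This is a counterpart with torsion of Beauville's theorem on Hilbert schemes of K3 surfaces and tori \cite{Be}. Unlike in the K\"ahler case, the natural complex structure of $S^{[j]}$ is not part of the hypercomplex structure: it is parallel for the connection with the opposite torsion. For $j=2$, the manifold $N$ carries a strong $G_2$-structure with torsion.

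Our second result concerns the reduction theorem itself \cite[Theorem 4.4]{Ca}, which starts from a strong KT structure on the whole Courant algebroid. That hypothesis can be dropped, and one then obtains every strong KT structure compatible with the reduced metric (Theorem \ref{thm:red}). The proof is a small modification of Cavalcanti's, but the theorem now applies to odd dimensional Lie groups. We obtain simply connected examples in dimensions 8 and 20 which are not of the known type, and the first of them is generalized hyper-K\"ahler.

This paper is organized as follows. Section \ref{sec:metric} fixes the notation and Section \ref{sec:red} contains the reduction theorem. In Section \ref{sec:hilb} we realize Hilbert schemes as families of instantons, and in Section \ref{sec:hol} we compute their holonomy. Section \ref{sec:ex} contains the $G_2$ example and the simply connected ones. Sections \ref{sec:hilb} and \ref{sec:hol} do not depend on Theorem \ref{thm:red}.

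\section{Metric structures on Courant algebroids}\label{sec:metric}

A generalized metric $\G$ on an exact Courant algebroid $\E$ over $M$ determines a Riemannian metric $g$, a closed 3-form $H$ and an isomorphism $\E\cong TM\oplus T^*M$. Under this isomorphism the anchor $\pi$ is the projection to $TM$, and
$$\IP{X+\xi,X+\xi}=\xi(X),\qquad \Cour{X+\xi,Y+\eta}=[X,Y]+\LL_X\eta-i_Yd\xi+i_Yi_XH .$$
The eigenbundles $V_\pm$ of $\G$ consist of the elements $X^\pm=X\pm gX$. The metric connections $\nabla^\pm=\nabla^g\pm\frac12g^{-1}H$ have torsion $\pm H$, and by \cite{Gu}
\begin{equation}\label{eq:bismut}
g(\nabla^+_XY,Z)=\IP{\Cour{X^-,Y^+},Z^+}.
\end{equation}

\begin{definition}
A {\it strong KT structure on $V_\pm$} is an orthogonal complex structure on $V_\pm$ whose $+i$-eigenbundle is involutive. A {\it strong HKT structure} is a triple of these on the same bundle, by default $V_+$, satisfying the quaternion relations. A {\it generalized K\"ahler} (resp.\ {\it generalized hyper-K\"ahler}) structure is a strong KT (resp.\ HKT) structure on each of $V_+$ and $V_-$.
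\end{definition}

Strong HKT structures are called hyper KT in \cite{Ca}. A strong KT structure on $V_\pm$ is the same as an integrable orthogonal complex structure $I$ on $M$ with $H=\mp d^c\omega$, that is, with $\nabla^\pm I=0$ \cite[Proposition 3.5]{Ca}. In this case $\delbar H^{2,1}=0$.

We call $(M,g,H)$ {\it decomposable} if it is a Riemannian product of two manifolds of positive dimension and $H$ is a sum of forms pulled back from the factors. We call a compact strong HKT manifold {\it standard} if its universal cover is such a product of a compact hyper-K\"ahler manifold and a Lie group with bi-invariant metric and flat $\nabla^+$, where either factor may be a point. We will use three known facts.

\begin{theo}\label{thm:known}
Let $M^{4j}$ be a compact strong HKT manifold.
\begin{enumerate}
\item There is a function $f$ with $(\mathrm{Ric}^g+\nabla^2f)(X,X)=\frac14|i_XH|^2$ for all $X$ {\em\cite[Proposition 8.14]{GS}}.
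\item If $\Hol(\nabla^+)=Sp(j)$, then $H=0$ {\em\cite[Section 2]{BFGV}}.
\item If $\nabla^+H=0$, then $M$ is standard {\em\cite[Section 3]{BFGV}}.
\end{enumerate}
\end{theo}

\section{Reduction of metric structures}\label{sec:red}

\subsection{Reduction of strong KT structures}

We work in the setting of \cite[Section 4]{Ca}. An extended action of a connected group $G$ preserves $\G$, the group acts freely and properly on a leaf $P$, and the distribution $K$ generated by the action is isotropic over $P$. After restricting to $P$ we may assume that $M=P$ and that $K$ is spanned by a bracket preserving map $\Psi:\fr g\to\Gamma(\E)$. Then $\E^{red}=(K^\perp/K)/G$, and its bracket is induced by the bracket of invariant sections of $K^\perp$.

Let $W_\pm=V_\pm\cap K^\perp$. By \cite[Sections 4.1 and 4.2]{Ca}, $K^\perp=W_+\oplus W_-\oplus K$, and the projection $p:K^\perp\to\E^{red}$ identifies $W_\pm/G$ isometrically with $V_\pm^{red}$. Each of $\tau_\pm=\pi(W_\pm)$ is the horizontal distribution of a principal connection on $P\to P/G$.

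\begin{theo}\label{thm:red}
The projection $p$ gives a bijection between
\begin{itemize}
\item invariant orthogonal complex structures on $W_+$ whose $+i$-eigenbundle $L$ is such that $L\oplus K_\C$ is involutive, and
\item strong KT structures on $V_+^{red}$.
\end{itemize}
The same holds for $W_-$. Further, if $X$ is an invariant section of $\tau_-$ and $Y,Z$ are invariant sections of $\tau_+$, with projections $\check X,\check Y,\check Z$, then
\begin{equation}\label{eq:redconn}
g^{red}(\nabla^{+}_{\check X}\check Y,\check Z)=g(\nabla^+_XY,Z).
\end{equation}
\end{theo}

\begin{proof}
Since $W_+/G\cong V_+^{red}$, only integrability has to be compared. The bundle $L\oplus K_\C$ is isotropic, so its involutivity can be tested on a local frame. We take a frame formed by invariant sections of $L$ and sections $\Psi(\gamma)$. The $\Psi(\gamma)$ are closed under the bracket and commute with invariant sections. So the condition is that $\Cour{e_1,e_2}\in\Gamma(L\oplus K_\C)$ for all invariant $e_1,e_2\in\Gamma(L)$, which says exactly that $p(L)$ is involutive.

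For \eqref{eq:redconn}, apply \eqref{eq:bismut} in $\E$ to $X^-,Y^+,Z^+$, and in $\E^{red}$ to their images under $p$.
\end{proof}

Theorem 4.4 of \cite{Ca} is the case in which the complex structure of $W_+$ is the restriction of a strong KT structure on the ambient $V_+$. Applying Theorem \ref{thm:red} to several complex structures at once covers strong HKT, generalized K\"ahler and generalized hyper-K\"ahler structures. A formula for the reduced Bismut connection equivalent to \eqref{eq:redconn} was given by Wang \cite{Wa}.

\subsection{Reduction of Lie groups}

Let $U$ be a compact connected Lie group with a bi-invariant metric $(\cdot,\cdot)$. Let $H$ be the Cartan form for which the left invariant fields $a^L$, $a\in\fr u$, are $\nabla^+$-parallel; the right invariant fields $a^R$ are then $\nabla^-$-parallel. The sections $a_+=(a^L)^+$ and $a_-=-(a^R)^-$ trivialize $V_+$ and $V_-$, and satisfy
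$$\IP{a_\pm,b_\pm}=\pm(a,b),\qquad\Cour{a_\pm,b_\pm}=[a,b]_\pm,\qquad \Cour{a_+,b_-}=0 .$$

Let $G$ be compact and connected, and let $\rho_\pm:G\to U$ be homomorphisms. Assume that $|\rho_+\gamma|=|\rho_-\gamma|$ for all $\gamma\in\fr g$, and that the action $x\mapsto\rho_-(k)^{-1}x\rho_+(k)$ is free. Then $\Psi(\gamma)=(\rho_+\gamma)_++(\rho_-\gamma)_-$ is an isotropic extended action preserving $\G$. We have $W_\pm=U\times\fr m_\pm$, where $\fr m_\pm=\rho_\pm(\fr g)^\perp$.

\begin{prop}\label{prop:group}
A $G$-invariant orthogonal complex structure on $\fr m_\pm$ whose $+i$-eigenspace is a subalgebra of $\fr u_\C$ induces a strong KT structure on $V_\pm^{red}$. If $\fr m_-+[\fr m_-,\fr m_-]=\fr u$, then the holonomy of $\nabla^+$ on $U/G$ is the image of $G$ in $SO(\fr m_+)$. The same holds with the signs exchanged.
\end{prop}

\begin{proof}
The first claim follows from Theorem \ref{thm:red} and the bracket relations. Next, $\tau_+$ identifies $T(U/G)$ with $U\times_G\fr m_+$. Left invariant fields are $\nabla^+$-parallel on $U$, so by \eqref{eq:redconn} the reduced $\nabla^+$ is the connection induced on this associated bundle by the principal connection $\tau_-$. Now $\tau_-$ is the right invariant distribution defined by $\fr m_-$, so the hypothesis says that $\tau_-+[\tau_-,\tau_-]=TU$. Hence the curvature of $\tau_-$ spans $\fr g$, and its holonomy is $G$ by the Ambrose--Singer theorem.
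\end{proof}

This is a geometric form of the supersymmetric coset construction of \cite{KS,VP}, with independent left and right embeddings.

\section{Hilbert schemes and instantons}\label{sec:hilb}

\subsection{Instantons on the Hopf surface}

Let $\Gamma\subset\C^*$ be discrete and cocompact, and identify $\C^2$ with $\HH$ so that scalars act on the left. The Hopf surface $S=\Gamma\backslash\HH^*$ is a principal bundle $\varpi:S\to\C P^1$ for the elliptic curve $T=\C^*/\Gamma$. We recall that $H^2(S;\R)=0$, $\chi(\OO_S)=0$ and $K_S=\varpi^*\OO(-2)$. Moreover $S$ has no nonzero holomorphic 1-forms, and its meromorphic functions are pulled back from $\C P^1$.

The metric $|dx|^2/|x|^2$ on $\HH^*$ is bi-invariant. The complex structure $I_-v=iv$ of $S$ is right invariant, hence $\nabla^-$-parallel. If $e_1,e_2,e_3$ are the imaginary units, then $I_av=xe_ax^{-1}v$, for $v\in T_x\HH^*$, defines the usual left invariant hypercomplex structure, which is $\nabla^+$-parallel. All four complex structures induce the same orientation and are preserved by $T$.

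Let $\MM$ be the moduli space of irreducible anti-self-dual connections on an $SU(n)$-bundle over $S$. It is smooth, since $S$ is conformally flat with positive scalar curvature \cite{AHS}. We use the following theorem of \cite{LT,Hi,MV}, in the form given in \cite[Examples 5.3, 5.4 and 5.6]{Ca}. Its last sentence is the Kobayashi--Hitchin correspondence \cite{Bu,LT}.

\begin{theo}\label{thm:inst}
The space $\MM$ has a generalized metric, a strong HKT structure $(I_1,I_2,I_3)$ on $V_+$ and a strong KT structure $I_-$ on $V_-$. They are induced by the corresponding structures of $S$, and hence are $T$-invariant. The complex manifold $(\MM,I_-)$ is the moduli space of stable holomorphic bundles on $(S,I_-)$ with trivial determinant and the given rank and $c_2$.
\end{theo}

Let $A\cong\Z_n^2$ be the $n$-torsion subgroup of $T$. Each component of the fixed point set $\MM^A$ is a complex submanifold for all four complex structures. Since $d^c$ commutes with restriction to complex submanifolds, it inherits all the structures in Theorem \ref{thm:inst}.

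\begin{lem}\label{lem:dim}
If $c_2=nj$, every component of $\MM^A$ has complex dimension $2j$.
\end{lem}

\begin{proof}
Let $[E]\in\MM^A$. Since $E$ is simple, $A$ acts canonically on $\End_0E$, and the tangent space of $\MM^A$ is $H^1(\End_0E)^A$. We have $H^0(\End_0E)=0$. Also $H^2(\End_0E)=0$, by Serre duality and because $K_S$ embeds in $\OO_S$. As $A$ acts freely on $S$, Riemann--Roch on $S$ and on $S/A$ gives
$$\dim H^1(\End_0E)^A=-\chi(\End_0E)/n^2=2nc_2/n^2=2j.\qedhere$$
\end{proof}

\subsection{From subschemes to stable bundles}

The Hilbert scheme (or Douady space) $S^{[j]}$ is a compact connected complex manifold of dimension $2j$. Fix $j\geq1$ and an integer $n>j+1$ which is prime to $j$ and to the order of the torsion subgroup of $\Gamma$. We construct a map $S^{[j]}\to\MM^A$ by elementary modifications along the fibres of $\varpi$. The construction is modelled on Bridgeland's relative Fourier--Mukai transforms for algebraic elliptic surfaces \cite{Br}.

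Let $\LL$ be a line bundle of degree $n$ on $T$, and let $\VV=H^0(T,\LL)\cong\C^n$. The theta group $\Theta$ consists of the automorphisms of $\LL$ covering translations. By \cite{Mu} it is a central extension of $A$ by $\C^*$ and acts irreducibly on $\VV$. Lifts $h_a$ of the elements $a\in A$ form a basis of $\End\VV$, and $\Theta$ acts on them by conjugation through pairwise distinct characters.

For a finite subscheme $Z\subset S$, the action $m:T\times Z\to S$ is a finite map. Let $F_Z=m_*(\LL\boxtimes\OO_Z)$, and define $E_Z$ as the kernel of
$$\ev:\VV\otimes\OO_S\longrightarrow F_Z,\qquad \ev(s\otimes\phi)(t,z)=s(t)\phi(tz).$$
The functor $\mathcal F\mapsto m_*(\LL\boxtimes\mathcal F)$ is exact. So $F_Z$ is filtered by line bundles of degree $n$ on fibres of $\varpi$, one for each point of $Z$ counted with multiplicity.

Translation by $a\in A$ carries $E_Z$ to $E_{aZ}$. Also $E_Z$ is preserved by the diagonal action of $\Theta$ on $\VV\otimes\OO_S$, because $\ev$ is equivariant. Hence, letting $h_a$ act on $\VV$ alone,
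\begin{equation}\label{eq:equiv}
h_aE_Z=E_{a^{-1}Z}.
\end{equation}

\begin{lem}\label{lem:bundle}
If $Z$ has length $l<n$, then $\ev$ is surjective and $E_Z$ is locally free of rank $n$, with $c_2(E_Z)=nl$. We have $\det E_Z=\det\VV\otimes\OO(-\varpi^*C_Z)$, where $C_Z=\varpi_*[Z]$ is an effective divisor of degree $l$. The $E_Z$ form a holomorphic family over $S^{[l]}$.
\end{lem}

\begin{proof}
The fibre $m^{-1}(x)$ is the subscheme $D_x\subset T$ obtained by pulling $Z$ back along the embedding $t\mapsto t^{-1}x$. It has length at most $l$. At $x$, the map $\ev$ is the restriction $H^0(T,\LL)\to H^0(D_x,\LL)$, which is onto because $\deg\LL(-D_x)>0$.

The filtration of $F_Z$ shows that it has projective dimension one, so $E_Z$ is locally free. It also gives the determinant, and $\chi(F_Z)=nl$. By Riemann--Roch, $c_2(E_Z)=-\chi(E_Z)=nl$.

Finally, apply the construction to the universal subscheme. The resulting sheaf $F$ is flat over $S^{[l]}$ and its formation commutes with base change. So the kernel of the surjection $\ev$ is a vector bundle restricting to $E_Z$ on each $S\times\{Z\}$.
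\end{proof}

\begin{lem}\label{lem:hom}
For $Z,Z'\in S^{[j]}$, the space $\Hom(E_Z,E_{Z'})$ is spanned by the $h_a$ with $Z=aZ'$. The group $A$ acts freely on $S^{[j]}$, and hence $E_Z$ is simple.
\end{lem}

\begin{proof}
First we show that $E_Z\subset E_{Z'}$ implies $Z=Z'$. The inclusion $\OO_{Z\cup Z'}\subset\OO_Z\oplus\OO_{Z'}$ gives $E_{Z\cup Z'}=E_Z\cap E_{Z'}=E_Z$. If $Z\ne Z'$, choose $Z_1$ of length $j+1$ with $Z\subset Z_1\subset Z\cup Z'$. Then $E_{Z_1}=E_Z$, which contradicts the formula for $c_2$, since $j+1<n$.

A morphism $E_Z\to E_{Z'}$ is a meromorphic function with values in $\End\VV$. So it has the form $\sum_af_ah_a$, with $f_a$ rational functions on $\C P^1$. The group $\Theta$ acts on $\Hom(E_Z,E_{Z'})$ and the summands transform by distinct characters, so each $f_ah_a$ is itself a morphism. If $f_a\neq0$, taking determinants gives
$$n\operatorname{div}(f_a)+C_Z\geq C_{Z'}.$$
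Since $\deg C_Z=j<n$, the function $f_a$ has no poles and is constant. By \eqref{eq:equiv}, $E_{a^{-1}Z}\subset E_{Z'}$, so $Z=aZ'$. The converse follows from \eqref{eq:equiv}.

Lastly, $A$ acts freely on $S$, so the order of an element preserving $Z$ divides both $j$ and $n$.
\end{proof}

\begin{lem}\label{lem:stable}
The bundle $E=E_Z$ is stable for every $Z\in S^{[j]}$.
\end{lem}

\begin{proof}
Every nonzero $\Theta$-invariant subsheaf of $E$ has rank $n$. Indeed, it defines a meromorphic map from $S$ to a Grassmannian of $\VV$. This map is constant on a general fibre of $\varpi$, so its value there is a $\Theta$-invariant subspace of $\VV$.

Since $A$ acts by isometries, $\Theta$ preserves slopes. The maximal destabilizing subsheaf, which exists and is unique on Gauduchon manifolds \cite{Bru}, is therefore invariant. Hence $E$ is semistable, of slope $\mu$ say.

Suppose that $E$ is not stable, and let $F$ be a saturated subsheaf of slope $\mu$ and least positive rank. Then $F$ is stable of rank less than $n$. It is reflexive, hence locally free. Choose a maximal collection $F_1,\dots,F_s$ of $\Theta$-translates of $F$ whose sum is direct, and let $F'$ be the saturation of that sum. The quotient $E/F'$ is zero or semistable of slope $\mu$, so any translate of $F$ maps to it either injectively or by zero. Maximality excludes the first case. Thus $F'$ contains all the translates, whose sum is invariant, and so $F'=E$.

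It follows that $s\geq2$, and that $\bigoplus F_i\to E$ is an injection between bundles of the same rank and degree. Its determinant cannot vanish along a divisor, so it is an isomorphism. This contradicts the simplicity of $E$.
\end{proof}

\begin{theo}\label{thm:hilb}
For every $j\geq1$, the Hilbert scheme $S^{[j]}$ has a generalized metric with a strong HKT structure on $V_+$, such that the natural complex structure of $S^{[j]}$ is a strong KT structure on $V_-$. More precisely, for $n$ as above, $S^{[j]}$ is an unramified $n^2$-fold cover of a compact component of $\MM^A$, where $\MM$ is the moduli space of $SU(n)$-instantons with $c_2=nj$.
\end{theo}

\begin{proof}
The bundle $\varpi^*\OO(j)$ is associated to a character of $\Gamma$. By the choice of $n$, this character has an $n$-th root. The root defines a translation invariant line bundle $\Lambda$ with $\Lambda^n\cong\varpi^*\OO(j)$.

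By Lemmas \ref{lem:bundle} and \ref{lem:stable}, $Z\mapsto E_Z\otimes\Lambda$ is a holomorphic map $S^{[j]}\to(\MM,I_-)$. Its image lies in $\MM^A$, because $E_Z$ is $\Theta$-equivariant. By Lemma \ref{lem:hom} it induces an injective map from the compact manifold $S^{[j]}/A$. By Lemma \ref{lem:dim} this is an injective holomorphic map between manifolds of the same dimension, so it is an isomorphism onto a component of $\MM^A$. We pull back the structures of that component.
\end{proof}

\begin{remark}
These instantons descend to $PU(n)$-instantons of charge $j/n<1$ on $S/A$. If $\Gamma$ is generated by a positive real number, then $S/A=S^3/\Z_n\times S^1$, which is the setting of \cite[Section 8]{Wi}.
\end{remark}

\section{Holonomy}\label{sec:hol}

Throughout this section $j\geq2$, and $M=S^{[j]}$ has any structure as in the first sentence of Theorem \ref{thm:hilb}. Types of forms and holomorphic objects refer to the natural complex structure $I_-$.

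Let $S^j_*\subset S^j$ be the set of tuples with at least $j-1$ distinct entries, and let $\Delta=\bigsqcup\Delta_{ab}\subset S^j_*$ be the set where two entries agree. Let $\beta:\widetilde S\to S^j_*$ be the blow-up along $\Delta$. We use two facts from \cite[\S6]{Be}. First, $\pi_1(M)\cong H_1(S;\Z)=\Gamma$. Second, the quotient of $\widetilde S$ by the symmetric group is the open set $M_*\subset M$ of subschemes supported on at least $j-1$ points. We write $\sigma:\widetilde S\to M_*$ for the quotient map. For a coordinate ball $B\subset S$ centred at $0$, we define $B^j_*$, $\widetilde B$ and $B^{[j]}_*\subset M_*$ in the same way.

\subsection{Parallel tensors as holomorphic tensors}

The first lemma is a local form of an observation of Bismut \cite{Bi}, which was applied to Bismut--Hermitian--Einstein metrics in \cite{GJS}.

\begin{lem}\label{lem:phi}
Suppose that $H^{2,1}=\delbar b$ on an open set, with $b$ of type $(2,0)$. On this set define
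$$\phi:T_\C M\to T^{1,0}M\oplus(T^{1,0}M)^*,\qquad \phi(Y)=Y^{1,0}+(g+b)(Y,\cdot)|_{T^{1,0}M}.$$
Then $\phi$ is an isomorphism carrying $(\nabla^+)^{0,1}$ to $\delbar$, and $g$ to twice the natural pairing.
\end{lem}

\begin{proof}
The claim about $g$ is immediate, and implies that $\phi$ is an isomorphism. Let $X$ be of type $(0,1)$. We have $\nabla^+_XY=\nabla^-_YX+[X,Y]$, and $\nabla^-$ preserves types. Hence $(\nabla^+_XY)^{1,0}=\delbar_XY^{1,0}$. In particular, if $Z$ is a holomorphic vector field then $\nabla^+_XZ$ has type $(0,1)$. Using $\nabla^+=\nabla^-+g^{-1}H$ we find
\begin{align*}
X\,g(Y,Z)&=g(\nabla^+_XY,Z)+H(X,Z,Y^{1,0}),\\
X\,b(Y,Z)&=b(\nabla^+_XY,Z)+H(X,Y^{1,0},Z).
\end{align*}
The terms in $H$ cancel in the sum, which proves the claim for the second component of $\phi$.
\end{proof}

\begin{lem}\label{lem:split}
Every class $\kappa\in H^1(M,\Omega^2)$ vanishes on $B^{[j]}_*$.
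\end{lem}

\begin{proof}
For a blow-up along a smooth centre of codimension two, $\beta_*\Omega^2=\Omega^2$ and $R^1\beta_*\Omega^2\cong\Omega^1_\Delta$ (see \cite{RYY}). Each $\Delta_{ab}$ is the complement of a subset of codimension at least two in $S^{j-1}$, so it has no nonzero holomorphic 1-forms. Therefore $\sigma^*\kappa$ defines the zero section of $R^1\beta_*\Omega^2$ over $S^j_*$.

By the Leray spectral sequence, the restriction of $\sigma^*\kappa$ to $\widetilde B$ comes from $H^1(B^j_*,\Omega^2)$. Removing an analytic set of codimension at least three does not change the first cohomology of a vector bundle \cite{Sc}, and $B^j\setminus B^j_*$ has codimension at least four. So this group is $H^1(B^j,\Omega^2)=0$.

Finally, $\sigma:\widetilde B\to B^{[j]}_*$ is finite and surjective. Hence $\sigma^*$ is injective on Dolbeault cohomology, as one sees by pushing forward currents.
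\end{proof}

Write $D=T_0B^j=\C^2\otimes\C^j$, and let $R\subset\C^j$ be the hyperplane of vectors whose coordinates sum to zero. The space $\C^2\otimes R$ is symplectic. The group $Sp(\C^2\otimes R)\cong Sp(2j-2,\C)$ acts on $D$, fixing $\C^2\otimes R^\perp$.

\begin{prop}\label{prop:count}
For every $k$, the space of $\nabla^+$-parallel sections of $(T_\C M)^{\otimes k}$ embeds linearly in the space of $Sp(\C^2\otimes R)$-invariants in $(D\oplus D^*)^{\otimes k}$.
\end{prop}

\begin{proof}
Let $t$ be parallel. By Lemmas \ref{lem:phi} and \ref{lem:split}, $\phi(t)$ is a holomorphic tensor on $B^{[j]}_*$. Off the diagonals, the map from $B^j$ to $M$ is a local biholomorphism, so we can pull $\phi(t)$ back. By Hartogs' theorem the result extends to a holomorphic map
$$\hat t:B^j\to(D\oplus D^*)^{\otimes k}.$$
We show that $t\mapsto\hat t(0)$ is the required embedding.

The conjugate tensor $t'=\bar t$ is also parallel, and $g(t,t')=|t|^2$ is constant. So the natural pairing of $\hat t$ with $\hat t'$ is a constant on $B^j$, which is nonzero if $t\ne0$. This proves injectivity.

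Now work near a point of $\Delta_{12}$. Choose a basis of $\C^2$, let $(x,y)$ be the components of $z_1-z_2$, and let $w=(z_1+z_2,z_3,\dots,z_j)$. Then $u=x^2/2$, $v=y/x$ and $w$ are coordinates on $M$ near a point of the exceptional divisor. Along $y=0$ we have
$$\partial_u=x^{-1}\partial_x,\qquad\partial_v=x\,\partial_y .$$
Let $SL_2^{12}$ be the group $SL(2,\C)$ acting on $(x,y)$ and fixing $w$, and let $\lambda(x)=\mathrm{diag}(x^{-1},x)\in SL_2^{12}$. The components of $\phi(t)$ in the coordinates $(u,v,w)$ are given by $\lambda(x)^{-1}\hat t(x,0,w)$, and they stay bounded as $x\to0$. Therefore $\hat t(0,0,w)$ has no component of positive weight for $\lambda$.

The basis of $\C^2$ was arbitrary. So the same is true of every vector in the $SL_2^{12}$-orbit of $\hat t(0,0,w)$, and hence of every vector in the submodule that it generates. This submodule must then be trivial. By continuity $\hat t(0)$ is fixed by $SL_2^{12}$, and likewise by every $SL_2^{ab}$.

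Let $\epsilon_a$ be the standard basis of $\C^j$ and $P_{ab}$ the orthogonal projection onto the line through $\epsilon_a-\epsilon_b$. The Lie algebra of $SL_2^{ab}$ is $\fr{sl}_2\otimes P_{ab}$, and the $P_{ab}$ span the space $S^2R$ of symmetric endomorphisms of $R$. For $h=\mathrm{diag}(1,-1)$ and $P,P'\in S^2R$ we have $[h\otimes P,h\otimes P']=1\otimes[P,P']$, and these elements span $1\otimes\Lambda^2R$. So the $SL_2^{ab}$ generate a group with Lie algebra
$$(\fr{sl}_2\otimes S^2R)\oplus(1\otimes\Lambda^2R)=\fr{sp}(\C^2\otimes R).\qedhere$$
\end{proof}

\subsection{The holonomy group and the universal cover}

\begin{theo}\label{thm:hol}
For $j\geq2$, the holonomy and the restricted holonomy of the Bismut connection $\nabla^+$ of $S^{[j]}$ both equal $Sp(j-1)$. The universal cover of $S^{[j]}$ is a Riemannian product $\R\times N$, where $N$ is compact, $H$ is pulled back from $N$, and $(N,g,H)$ is indecomposable.
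\end{theo}

\begin{proof}
{\it The splitting.} We have $b_1(M)=1$. With $f$ as in Theorem \ref{thm:known}(1), represent a nonzero class by a closed 1-form $\alpha$ satisfying $d^*(e^{-f}\alpha)=0$. The weighted Bochner formula gives
$$0=\int_M\big(|\nabla^g\alpha|^2+\tfrac14|i_{\alpha^\sharp}H|^2\big)e^{-f}\,\mathrm{vol}.$$
So $\nabla^g\alpha=0$ and $i_{\alpha^\sharp}H=0$. The universal cover therefore splits as $\R\times N$ and, being closed, $H$ is pulled back from $N$. The periods of $\alpha$ are discrete, so $\alpha$ defines a fibration of $M$ over a circle. Its fibres have finite fundamental group and are covered by $N$, so $N$ is compact.

{\it The holonomy.} The fields $\alpha^\sharp$ and $I_a\alpha^\sharp$ are $\nabla^+$-parallel, so the closure $\overline{\Hol}$ of the holonomy group lies in $Sp(j-1)$. As representations of $Sp(j-1)$, both $T_\C M$ and $D\oplus D^*$ consist of two copies of $\C^{2j-2}$ and a trivial $\C^4$. By Proposition \ref{prop:count}, $\overline{\Hol}$ and $Sp(j-1)$ thus have the same invariants in every tensor power of $T_\C M$. Every irreducible representation of $Sp(j-1)$ occurs in one of these powers. By the Peter--Weyl theorem, $Sp(j-1)/\overline{\Hol}$ is a point.

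The holonomy algebra is invariant under $\overline{\Hol}$, so it is an ideal of the simple algebra $\fr{sp}(j-1)$. If it were zero, the holonomy group would be a quotient of the abelian group $\pi_1(M)$ and could not be dense. So it is all of $\fr{sp}(j-1)$.

{\it Indecomposability.} Suppose that $(N,g,H)$ decomposes as $N_1\times N_2$. The holonomy group is then a product, so one of the factors, say $N_2$, has trivial holonomy. Then $\dim N_2\leq3$. As $N_2$ is compact, simply connected and parallelizable, $\dim N_2=3$.

It follows that $TN_1$ is the orthogonal complement of the vectors fixed by the holonomy, and is preserved by the $I_a$. So $N_1$ is a compact strong HKT manifold of dimension $4j-4$ with holonomy $Sp(j-1)$. By Theorem \ref{thm:known}(2) it is hyper-K\"ahler, and $\nabla^-=\nabla^+$ on $N_1$.

The tensor $I_-$ commutes with the holonomy of $\nabla^-$, and so with this copy of $Sp(j-1)$. Hence it preserves $TN_1$ and restricts to one of the K\"ahler structures of $N_1$. The corresponding holomorphic symplectic form pulls back to a holomorphic 2-form $\Omega$ on the universal cover of $M$, of constant nonzero length.

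Let $O\subset(\C^2\setminus0)^j$ be the set of tuples with distinct images in $S$. Its complement has codimension two, so $O$ is simply connected, and the local biholomorphism $O\to M$ lifts to the universal cover. Pull $g$ and $\Omega$ back to $O$. By Hartogs' theorem $\Omega$ extends first to $(\C^2\setminus0)^j$ and then to $\C^{2j}$. Take $q\in\Gamma$ with $|q|<1$. Multiplication by $q$ is an isometry of $O$, so all the forms $(q^m)^*\Omega$ have the same constant length. But they tend to zero as $m\to\infty$, because $\Omega$ is holomorphic at the origin. This is a contradiction.
\end{proof}

\begin{cor}
For $j\geq2$ the strong HKT manifold $S^{[j]}$ is not standard, and its torsion is not parallel. In particular it is not one of the homogeneous strong HKT manifolds of {\em\cite{BM}}.
\end{cor}

\begin{proof}
If it were standard, $N$ would be the product of a hyper-K\"ahler manifold and a compact group. The first factor would be nontrivial because $\nabla^+$ is not flat, and the second because $\dim N$ is odd. This contradicts Theorem \ref{thm:hol}. The rest follows from Theorem \ref{thm:known}(3) and \cite[Theorem 1.3]{BM}.
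\end{proof}

\section{Examples}\label{sec:ex}

\begin{example}[A strong $G_2$-structure with torsion]
For $j=2$, Theorem \ref{thm:hol} gives a compact, simply connected, indecomposable 7-manifold $(N,g,H)$. Its connection $\nabla^+$ has holonomy $Sp(1)$, acting on $\R^3\oplus\HH$. This group lies in $G_2$, so $N$ has a $G_2$-structure which is parallel for a connection with closed skew torsion. The compact examples of such structures surveyed in \cite{FF} are products or homogeneous.
\end{example}

For the simply connected examples we need a construction of Joyce \cite{Jo}. Suppose that $\fr u$ has an ideal $\fr{su}(m+2)$. Let $\fr s\cong\fr{su}(2)$ be its upper left block, with a basis $e_1,e_2,e_3$ satisfying the quaternion relations, and let $\fr f$ be the off-diagonal block. Let $\eta\in\fr u$ commute with $\fr s$ and have $|\eta|=|e_1|$. Put
$$\fr m(\eta)=\R\eta\oplus\fr s\oplus\fr f .$$
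Define $I_a$ as left multiplication by $e_a$ on $\R\eta\oplus\fr s\cong\HH$, with $\eta$ as the unit, and as $\mathrm{ad}\,e_a$ on $\fr f$. These are orthogonal and satisfy the quaternion relations. The $+i$-eigenspace of $I_a$ is the sum of $\C(\eta-ie_a)$ and the eigenspaces of $\mathrm{ad}\,e_a$ with eigenvalues $i$ and $2i$, so it is a subalgebra. The $I_a$ are invariant under every element of $U$ that fixes $\eta$ and $\fr s$.

\begin{example}[A generalized hyper-K\"ahler structure on $SU(3)$]\label{ex:su3}
Let $U=SU(3)\times S^1$. Give $\fr{su}(3)$ the metric $-\mathrm{tr}(ab)$, and let the standard generator $\zeta$ of the circle have $|\zeta|^2=18$. Put $d(z)=\mathrm{diag}(z,z,z^{-2})$; its generator $\delta$ has $|\delta|^2=6$. Take $G=S^1$ and
$$\rho_+(z)=(d(z)^2,1),\qquad\rho_-(z)=(d(z),z).$$
The generators $\xi_+=2\delta$ and $\xi_-=\delta+\zeta$ both have square length $24$. The action is simply transitive on the second factor, so it is free and $U/G\cong SU(3)$.

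We have $\fr m_\pm=\fr m(\eta_\pm)$, where $\eta_\pm$ is orthogonal to $\xi_\pm$ in the plane spanned by $\delta$ and $\zeta$. By Proposition \ref{prop:group} the quotient is generalized hyper-K\"ahler. Since $\delta\in[\fr f,\fr f]+\fr s$ and $(\delta,\xi_\pm)\neq0$, the hypothesis on brackets holds for both signs. So $\nabla^+$ and $\nabla^-$ both have holonomy $U(1)$. The connection is not flat, and there is no hyper-K\"ahler factor because $b_2(SU(3))=0$. Hence the structure is not standard.

As $\dim U=9$, there is no complex structure on $U$ to which \cite[Theorem 4.4]{Ca} could be applied. Non-flat Bismut--Hermitian--Einstein deformations of the group $S^3\times S^3$ were found in \cite{PR}.
\end{example}

\begin{remark}
The introduction of \cite{BFGV} asserts that the function $f$ of Theorem \ref{thm:known}(1) is constant on a compact simply connected strong HKT 8-manifold. We have not used this assertion, and Example \ref{ex:su3} does not satisfy it. Indeed, write the pushforward of the Haar measure as $e^{-f}\mathrm{vol}$. The bivector $\omega_1^{-1}$ is the projection of a left invariant bivector, whose divergence for the Haar measure is a multiple of $e_1^L$. So the Lee vector field is $\mathrm{grad}f$ plus a multiple of the Killing field induced by $\zeta$, and this characterizes the potential \cite[Section 2]{BFGV}. Since the metric is modelled on $\tau_+$, the function $e^{-f}$ is proportional to $g(\xi_+^L-\xi_-^R,\xi_+^L)=24-2(\delta,\mathrm{Ad}_{x^{-1}}\delta)$, which is not constant.
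\end{remark}

\begin{example}[A 2-connected example in dimension 20]
Let $U=SU(4)\times SU(3)$, with the metric $-\mathrm{tr}(ab)$ on both factors, and let $G=SU(2)$. Let $\rho_+$ be the lower right block embedding in $SU(4)$, and $\rho_-$ a block embedding in $SU(3)$. These induce the same metric on $\fr g$, and the action is free. The quotient has dimension 20, and it is 2-connected by the homotopy exact sequence.

Here $\fr m_+=\fr m(\eta)\oplus\fr{su}(3)$, with $\eta$ proportional to $\mathrm{diag}(i,i,-i,-i)$. The second summand is also of the form $\fr m(\eta')$, with $\eta'$ proportional to $\delta$. Moreover $\fr m_-+[\fr m_-,\fr m_-]=\fr u$. By Proposition \ref{prop:group}, the quotient is strong HKT with Bismut holonomy $SU(2)$. Since $b_2=0$, it is not standard. Bismut Ricci flat metrics on homogeneous spaces of this kind were studied by Lauret and Will \cite{LW}.
\end{example}

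The Hilbert schemes have the largest possible holonomy but infinite fundamental group, while the last two examples are simply connected but have smaller holonomy. We do not settle here whether a compact simply connected strong HKT manifold of dimension $4j$ can have holonomy $Sp(j-1)$.

\begin{thebibliography}{99}
\bibitem{ALLR} V. Apostolov, A. Lahdili, K.-H. Lee and F. Rochon, A gluing construction of $Z$-extremal K\"ahler metrics and new examples of Bismut Hermitian-Einstein 3-folds, arXiv:2609.25250.
\bibitem{AHS} M. Atiyah, N. Hitchin and I. Singer, Self-duality in four-dimensional Riemannian geometry, Proc. Roy. Soc. London A 362 (1978).
\bibitem{Be} A. Beauville, Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle, J. Differential Geom. 18 (1983).
\bibitem{BM} L. Bedulli and L. Marcocci, On homogeneous HKT manifolds and the Einstein condition, arXiv:2604.22404.
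\bibitem{Bi} J.-M. Bismut, A local index theorem for non K\"ahler manifolds, Math. Ann. 284 (1989).
\bibitem{Br} T. Bridgeland, Fourier--Mukai transforms for elliptic surfaces, J. Reine Angew. Math. 498 (1998).
\bibitem{BFGV} B. Brienza, A. Fino, G. Grantcharov and M. Verbitsky, On the structure of compact strong HKT manifolds, arXiv:2505.06058.
\bibitem{BS} B. Brienza and J. Streets, Hermitian curvature flow and HKT geometry, arXiv:2608.14358.
\bibitem{Bru} L. Bruasse, Harder--Narasimhan filtration on non K\"ahler manifolds, Internat. J. Math. 12 (2001).
\bibitem{Bu} N. Buchdahl, Hermitian-Einstein connections and stable vector bundles over compact complex surfaces, Math. Ann. 280 (1988).
\bibitem{BCG} H. Bursztyn, G. Cavalcanti and M. Gualtieri, Reduction of Courant algebroids and generalized complex structures, Adv. Math. 211 (2007).
\bibitem{BCG2} H. Bursztyn, G. Cavalcanti and M. Gualtieri, Generalized K\"ahler geometry of instanton moduli spaces, arXiv:1203.2385.
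\bibitem{Ca} G. Cavalcanti, Reduction of metric structures on Courant algebroids, arXiv:1203.0497.
\bibitem{FF} A. Fino and U. Fowdar, Strong $G_2$-structures with torsion: a survey and new examples, arXiv:2611.04460.
\bibitem{GJS} M. Garcia-Fernandez, J. Jordan and J. Streets, Non-K\"ahler Calabi--Yau geometry and pluriclosed flow, J. Math. Pures Appl. 177 (2023).
\bibitem{GS} M. Garcia-Fernandez and J. Streets, {\it Generalized Ricci flow}, Univ. Lecture Ser. 76, AMS, 2021.
\bibitem{Gu} M. Gualtieri, Branes on Poisson varieties, in {\it The many facets of geometry}, Oxford Univ. Press, 2010.
\bibitem{Hi} N. Hitchin, Instantons, Poisson structures and generalized K\"ahler geometry, Comm. Math. Phys. 265 (2006).
\bibitem{Jo} D. Joyce, Compact hypercomplex and quaternionic manifolds, J. Differential Geom. 35 (1992).
\bibitem{KS} Y. Kazama and H. Suzuki, New $N=2$ superconformal field theories and superstring compactification, Nucl. Phys. B 321 (1989).
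\bibitem{LW} J. Lauret and C. Will, Bismut Ricci flat generalized metrics on compact homogeneous spaces, Trans. Amer. Math. Soc. 376 (2023).
\bibitem{LT} M. L\"ubke and A. Teleman, {\it The Kobayashi--Hitchin correspondence}, World Scientific, 1995.
\bibitem{MV} R. Moraru and M. Verbitsky, Stable bundles on hypercomplex surfaces, arXiv:math/0611714.
\bibitem{Mu} D. Mumford, On the equations defining abelian varieties I, Invent. Math. 1 (1966).
\bibitem{Pa} G. Papadopoulos, On the rigidity of special and exceptional geometries with torsion a closed 3-form, arXiv:2511.20568.
\bibitem{PR} F. Podest\`a and A. Raffero, New inhomogeneous Bismut Hermitian-Einstein threefolds with large symmetry group, arXiv:2610.37102.
\bibitem{RYY} S. Rao, S. Yang and X. Yang, Dolbeault cohomologies of blowing up complex manifolds II: bundle-valued case, J. Math. Pures Appl. 133 (2020).
\bibitem{Sc} G. Scheja, Riemannsche Hebbarkeitss\"atze f\"ur Cohomologieklassen, Math. Ann. 144 (1961).
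\bibitem{VP} A. Van Proeyen, Realisations of $N=4$ superconformal algebras on Wolf spaces, Class. Quantum Grav. 6 (1989).
\bibitem{Wa} Y. Wang, Metric reduction in generalized geometry and balanced topological field theories, preprint, 2017.
\bibitem{Wi} E. Witten, Instantons and the large $\mathcal N=4$ algebra, arXiv:2407.20964.
\end{thebibliography}

\end{document}
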